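\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\def\A{{\cal A}}
\def\B{{\cal B}}
\def\H{{\cal H}}
\def\I{{\cal I}}
\def\M{{\cal M}}
\def\D{{\mathfrak D}}
\def\R{{\mathbb R}}
\def\e{\varepsilon}
\def\f{\varphi}
\def\k{\kappa}
\def\l{\lambda}
\def\o{\omega}
\def\r{\rho}
\def\Om{\Omega}
\def\p{{\sf p}}
\def\id{{\rm id}}
\def\PM{{\sf PM}}
\def\Diff{{\rm Diff}}
\def\Mob{\textsf{M\"ob}}

\title{{\bf Heat Kernel Bounds, Mutual Information\\
and the Existence of the Stress-Energy Tensor}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that a strongly additive M\"obius covariant net on $S^1$ is
diffeomorphism covariant, and so has a stress-energy tensor, if its
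conformal Hamiltonian obeys the Weyl type bound
$\log\Tr(e^{-tL_0})=O(1/t)$. Without strong additivity the same holds
for the dual net.

We also give a necessary and sufficient condition. The dual net is
diffeomorphism covariant if and only if the vacuum mutual information of
two intervals at distance $\e$ is $O(\log\frac1\e)$. The coefficient of
the logarithm then exists and is one sixth of the central charge of the
dual net.

It follows that the dual net of a conformal net is always conformal, and
that a conformal net with central charge $c$ obeys the law
$\frac c6\log\frac1\e$ exactly when it is strongly additive. No
rationality is assumed.
\end{abstract}

\section{Introduction}
This paper is about the origin of the Virasoro symmetry in chiral Quantum
Field Theory. The M\"obius symmetry of a net of von Neumann algebras on
$S^1$ comes from the modular structure of the vacuum. Diffeomorphism
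covariance, namely the existence of an energy density, is a further
axiom, and it fails in some models. It is an old problem to derive it
from Haag duality and a bound on the number of degrees of freedom.

We solve this problem under a bound of the type studied by Kawahigashi
and Longo \cite{KL}. Their idea is to read the leading coefficient of $\log\Tr(e^{-tL_0})$ as
an intrinsic ``noncommutative area'', which for modular nets is
proportional to the central charge. Our construction also resembles
their observation that the vacuum,
transported geometrically on each of several intervals, gives a state
whose modular group is geometric but not M\"obius. Both are used in
\cite{KL} for a net that already has diffeomorphism symmetry. Here
finiteness of the area provides the transported states, and their modular
groups produce the symmetry.

The plan is the following. Let $\A$ be a local M\"obius covariant net and
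$\A^d$ its dual net, so $\A=\A^d$ iff $\A$ is strongly additive (Appendix
\ref{nets}). Conformal means diffeomorphism covariant. We write $\I(\e)$
for the vacuum mutual information between $\A(-1,0)$ and $\A(\e,\infty)$.
\begin{itemize}
\item After a review of earlier work, we define in Sect.~\ref{mi} a number
$\k_\A\in[0,\infty]$. It measures the energy that must be placed on one
half-line to reproduce its vacuum correlations with another. It is finite
if $\I$ grows at most logarithmically, and if $\A$ is conformal.

\item In Sect.~\ref{heat} we show that $\k_\A$ is finite if
\begin{equation}\label{weyl}
\liminf_{t\to0^+}\ t\log\Tr(e^{-tL_0})<\infty\ .
\end{equation}
This is weaker than the two-dimensional log-ellipticity of \cite{KL}.

\item If $\k_\A<\infty$, one of the two half-lines can be translated with
the other held fixed. The Connes cocycles of the resulting states
implement piecewise M\"obius maps (Sect.~\ref{modular}). Refining a
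discretization of $S^1$, we obtain a representation of $\Diff(S^1)$
(Sect.~\ref{discr}). Thus \emph{condition \eqref{weyl} implies that
$\A^d$ is conformal} (Theorem \ref{main1}).

\item We then compute the central charge. We find that \emph{$\A^d$ is
conformal iff $\I$ grows at most logarithmically}, and in that case
\[
\lim_{\e\to0^+}\frac{\I(\e)}{\log(1/\e)}=\k_\A=\frac{c(\A^d)}6
\]
(Theorem \ref{main2}). If $\A$ is conformal, so is $\A^d$, and
$c(\A^d)\le c(\A)$ with equality iff $\A$ is strongly additive (Theorem
\ref{main3}).

\item The abstract inequalities between relative entropy and energy that
we use throughout are proved in Appendix \ref{math}.
\end{itemize}

\section{On the stress-energy tensor problem}
{\it Counterexamples.} The nets of the derivatives of the $U(1)$-current
have no stress-energy tensor \cite{GLW,Ko}; they are not strongly
additive. Infinite tensor products give strongly additive nets that are
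not conformal \cite{CW}; they have no character. So a theorem needs both
a duality condition and a phase space condition.

\smallskip\noindent
{\it Noether's theorem.} The split property gives local implementers of
the translations \cite{BDoL}. In some models with a stress-energy tensor,
this tensor can be recovered from them \cite{Ca}. The general results
known to us go in the opposite direction: a conformal net is split
\cite{MTW} and, by a recent theorem of Henriques and Tener \cite{HT},
$\Tr(e^{-tL_0})<\infty$ for all $t>0$. Neither is used in the proof of
Theorem \ref{main1}.

\smallskip\noindent
{\it The logarithmic law.} Longo and Xu \cite{LX} proved
$\I(\e)\sim\frac c6\log\frac1\e$ for free fermions and their finite index
subnets. They found a constant term given by the global index, and
conjectured the same for rational nets. Xu pursued this in \cite{X1} and,
with the help of \cite{HT}, in the very recent paper \cite{X2}. We claim
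no novelty for the finiteness of $\I$ or for the completely rational
case. Identifying the coefficient with $c/6$ is the step that links the
entropic $c$-theorem to the Virasoro central charge \cite{KF}, and this
equality is conjectured for all chiral nets with finite mutual
information in \cite{Ras}. Theorem \ref{main3} determines when it holds.
It fails for the Virasoro nets with $c>1$.

\smallskip\noindent
{\it Entropy and energy.} Theorem \ref{ant} is a dual form, free of domain
assumptions, of the formula of Wall \cite{Wa} and Ceyhan-Faulkner
\cite{CF} for the derivative of the relative entropy, see also \cite{HL}.
The cocycle flow and the sum rule in Appendix \ref{math} are ideas from
these works. Theorem \ref{bek} is a bound of Bekenstein type, cf.\
\cite{Lo}. The Riccati inequality in Lemma \ref{ric} is modelled on the
two-dimensional quantum null energy condition of \cite{KoL}.

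\smallskip\noindent
{\it Thermal states.} KMS states for the translations are derived from
log-ellipticity in \cite{BDL}. We shall need one that is locally normal,
with an entropy estimate. The half-sided modular inclusions of a KMS
state were studied in \cite{BY}.

\section{Mutual information and energy}\label{mi}
Until Theorem \ref{main1} we assume that $\A$ is split. This follows from
\eqref{weyl} by \cite{BDL}, and from conformal covariance by \cite{MTW}.
For $\e>0$ we then have
$\A(-1,0)\vee\A(\e,\infty)\simeq\A(-1,0)\otimes\A(\e,\infty)$, and
\[
\I(\e)\equiv S(\o|\o\otimes\o)
\]
is the Araki relative entropy on this algebra. For a non-split net we put
$\I=\infty$. Any two intervals with disjoint closures are M\"obius
equivalent to such a pair.

On a tensor product whose last factor is $\H$, the symbols $P$ and
$\tau_s$ stand for $1\otimes P$ and $\id\otimes\tau_s$. Writing $h\le P$
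includes that $h$ is bounded and selfadjoint.

\subsection{The invariant $\k_\A$}
Let $\D\equiv\bigcup_{R>1}\A(-R,0)\otimes\A(1,R)\subset B(\H\otimes\H)$.
For $s>-1$ let $\pi_s$ be the locally normal representation of $\D$ on
$\H$ with $\pi_s(x\otimes y)=x\,\tau_s(y)$, and let
$\o_s\equiv\o\circ\pi_s$. We define
\[
\k_\A\equiv2\pi\sup\{\o_0(h):\ h\in\D,\ h\le P\}\ .
\]
\begin{proposition}\label{lower}
$\k_\A\le\liminf_{\e\to0^+}\I(\e)/\log(1/\e)$.
\end{proposition}
\begin{proof}
Let $h\in\A(-R,0)\otimes\A(1,R)$, $h\le P$. For $a\le1/R$ the operator
$a^{-1}(\delta_a\otimes\delta_a)(h)$ belongs to
$\A(-1,0)\otimes\A(a,\infty)$ and is $\le P$. Theorem \ref{ant}, with
reference vector $\Om\otimes\Om$, gives
\[
\I(a')\ge\I(a)+2\pi\o_0(h)\,\frac{a-a'}{a},\qquad 0<a'<a\le1/R\ .
\]
Summing over finer and finer partitions of $[\e,1/R]$ we get
$\I(\e)\ge2\pi\o_0(h)\log\frac1{R\e}$.
\end{proof}

\subsection{An upper bound for conformal nets}
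\begin{lemma}\label{qei}
Let $\A$ be conformal with central charge $c$, let $N$ be a von Neumann
algebra and $a'<a$. Let $\r$ be a normal state of $N\otimes\A(a',\infty)$
that restricts to $\o$ on the second factor. If
$h\in N\otimes\A(a,\infty)$ and $h\le P$, then
$\r(h)\le c/(12\pi(a-a'))$.
\end{lemma}
\begin{proof}
Take a smooth function $0\le v\le1$, equal to $0$ on $(-\infty,a']$ and
to $1$ on $[a,\infty)$. Put $v_n=\frac1n+(1-\frac1n)v$ on $[-n,\infty)$.
Further to the left let $v_n$ rise smoothly to $2$, stay there for a
while and return to $1$, with slopes $O(1/n)$ over lengths $n$. For large
$n$ the plateau can be chosen so that $\int(v_n^{-2}-1)=0$. Then
$(g_n^{-1})'=v_n^{-2}$ defines a diffeomorphism $g_n$ with compact
support in $(-\infty,a]$. As $U(g_n)$ commutes with $h$, eq.\
\eqref{schw} gives
\[
h\le U(g_n)PU(g_n)^*=T(v_n^2)+\frac c{12\pi}\int v_n'^2\ .
\]
Now $v_n\to v$ pointwise and boundedly, and $\int v_n'^2\to\int v'^2$.
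By \eqref{dens} we obtain $h\le Q\equiv T(v^2)+\frac c{12\pi}\int v'^2$,
first on vectors that are finite sums of tensors with second factor in
$\H^\infty$. These form a core, so the inequality holds in general. The
case $h=0$ shows $Q\ge0$. Since $Q$ is affiliated with $\A(a',\infty)$,
we have $\r(h)\le\o(Q)=\frac c{12\pi}\int v'^2$. The infimum of the
integral is $1/(a-a')$.
\end{proof}
\begin{proposition}\label{upper}
If $\A$ is conformal with central charge $c$, then $\k_\A\le c/6$ and
\[
\I(\e)\le\I(1)+\frac c6\log\frac1\e<\infty,\qquad0<\e\le1\ .
\]
\end{proposition}
\begin{proof}
Let $a'\to0^+$ in Lemma \ref{qei}. With $a=1$ we get $\k_\A\le c/6$. By
Theorem \ref{ant} we also get $\I(a)\le\I(b)+\frac c6\frac{b-a}a$ for
$0<a<b$, and we sum as before.

That $\I(1)<\infty$ follows from nuclearity (cf.\ \cite{PW,X2}); here is
the argument. Put $I_1=(-1,0)$ and $I_2=(1,\infty)$. By \cite{BDL} the
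closure $X$ of $\Delta_{I_1'}^{1/4}\Delta_{I_2}^{-1/4}$ has the same
singular values as $e^{-\ell L_0}$ for some $\ell>0$. Their square roots
are summable by \cite{HT}. For $x\in\A(I_1)$, $y\in\A(I_2)$ we have
\[
\o(xy)=(\Delta_{I_1}^{1/4}x^*\Om,X\Delta_{I_2}^{1/4}y\Om)\ .
\]
Expanding $X$ and using the Jordan decomposition, we get
$\o=\sum_k\mu_k\,\sigma_k\otimes\sigma'_k$ with normal states
$\sigma_k,\sigma'_k$ and $Z\equiv\sum|\mu_k|^{1/2}<\infty$. Put
$\sigma=Z^{-1}\sum|\mu_k|^{1/2}\sigma_k$, and define $\sigma'$ likewise.
Then $\o\le Z^2\sigma\otimes\sigma'$, so
$\I(1)\le S(\o|\sigma\otimes\sigma')\le2\log Z$.
\end{proof}

\section{Heat kernel bound and thermal states}\label{heat}
In this section only M\"obius covariance is available. We write $S_I(\r)$
for the entropy of $\r$ relative to $\o$ on $\A(I)$, and $|I|$ for the
length of $I\subset\R$.

\subsection{Local entropies and total energy}
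The following inequality replaces the missing energy density.
\begin{theorem}\label{bek}
For disjoint bounded intervals $I_1,\dots,I_n$ and a normal state $\r$ of
$B(\H)$,
\[
\sum_{i=1}^n\frac{S_{I_i}(\r)}{|I_i|}\le2\pi\r(P)\ .
\]
\end{theorem}
\begin{proof}
We use Appendix \ref{math} with $M=\A(0,\infty)$. We claim that
\begin{equation}\label{lP}
l-\p(l)\le2\pi P,\qquad l=l^*\in\A(0,1)\ .
\end{equation}
Averaging $\delta_\l(l)$ over $\l\le1$ close to $1$, we may assume that
$l$ is norm continuous under the modular group of $M$. Given $\e>0$ there
is then an entire selfadjoint $l_1\in M$ with $\|l_1-l\|\le\e$. For $b>1$,
Lemma \ref{restr} provides $l'\in\A(b,\infty)$ with $\o(l')\le0$ and
$l_1-\p(l_1)-l'\le2\pi bP$. Hence
\[
\big(l-\p(l)-2\e\big)+\big(\o(l')-l'\big)\le2\pi bP\ .
\]
By Cor.~\ref{drop} the second bracket can be omitted. This gives
\eqref{lP}.

Let $\p_I$ be the functional $\p$ of $(\A(I),\o)$. By \eqref{var} and the
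monotonicity of the relative entropy, $\p\le\p_{(0,1)}$ on $\A(0,1)$. So,
by covariance, $(l_i-\p_{I_i}(l_i))/|I_i|\le2\pi P$ for all selfadjoint
$l_i\in\A(I_i)$. By Cor.~\ref{add} and induction the sum of these
operators is also $\le2\pi P$. Apply $\r$ and use \eqref{var}.
\end{proof}
\begin{proposition}\label{kms}
If \eqref{weyl} holds, there is a locally normal state $\f$ of
$\bigcup_R\A(-R,R)$ that is KMS for $\tau$ at inverse temperature $2\pi$,
and a constant $C$, such that $S_I(\f)\le C|I|^2$ for all bounded $I$.
\end{proposition}
\begin{proof}
The operator $H_r\equiv P+r^{-2}K$ is conjugate to $2L_0/r$ by a dilation.
It generates the flow $\beta^r_s(x)=r\tan(\arctan(x/r)+s/r)$, which tends
to the translations as $r\to\infty$. Let $\r_r$ be the Gibbs state of
$H_r$ at inverse temperature $2\pi$. The function $\log\Tr(e^{-tL_0})$ is
convex and non-negative, so
\[
\r_r(P)\le\r_r(H_r)\le\tfrac1\pi\log\Tr(e^{-2\pi L_0/r})\le C_1r
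\]
along a sequence $r\to\infty$.

Fix $I$ of length $\ell$. For large $r$ the intervals $\beta^r_{j\ell}I$,
$0\le j\le r/2\ell$, are disjoint and of length at most $2\ell$. The state
$\r_r$ has the same relative entropy on all of them. Theorem \ref{bek}
gives $S_I(\r_r)\le8\pi C_1\ell^2$.

Let $y_n\ge0$ be a bounded sequence in $\A(I)$ tending strongly to $0$.
By \eqref{var}, $\l\r_r(y_n)\le8\pi C_1\ell^2+\p_I(\l y_n)$ for all
$\l>0$, so $\r_r(y_n)\to0$ uniformly in large $r$. By this equicontinuity
and separability, a subsequence of $\r_r$ converges on each $\A(I)$ to a
normal state $\f$. The entropy bound passes to $\f$ by \eqref{var}.
Equicontinuity also gives
$\r_r(x\,e^{isH_r}ye^{-isH_r})\to\f(x\tau_s(y))$ for local $x,y$, and the
same in the opposite order. The KMS functions are bounded by
$\|x\|\|y\|$, so the KMS condition holds in the limit.
\end{proof}

\subsection{Finiteness of $\k_\A$}
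We work in the GNS representation of $\f$, with cyclic vector $\Phi$. Let
$\M$ be the von Neumann algebra generated by all local observables, and
$\M_x$ the one generated by the algebras $\A(x,R)$, $R>x$. The modular
group of $\M$ is $\tau_{-2\pi t}$. The vector $\Phi$ is cyclic for $\M_0$,
because $s\mapsto\tau_s(y)\Phi$ extends analytically to a strip. So
$\M_0\subset\M$ is a half-sided modular inclusion. By Wiesbrock's theorem
\cite{AZ} there is a one-parameter unitary group $V$ with
\begin{equation}\label{wies}
V(u)\Phi=\Phi,\qquad V(u)\M V(u)^*=\M_{\log u}\quad(u>0)\ .
\end{equation}

Let $N$ be a finite-dimensional $C^*$-algebra. Let $\psi$ be a normal state
of $N\otimes\M_0$ that restricts to $\f$ on $\M_0$ and to a faithful state
$\psi_N$ on $N$. Denote by $F(x)$ the relative entropy
$S(\psi|\psi_N\otimes\f)$ on $N\otimes\M_x$. It is finite and
non-increasing. Put $\gamma=24C$.
\begin{lemma}\label{slope}
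The function $F(x)+\gamma x^2$ is convex on $(0,\infty)$. Moreover, let
$0<x<y<z$, $\bar J\subset(y,z)$ and $h\in N\otimes\A(J)$ with $h\le P$.
Then
\begin{equation}\label{hF}
2\pi\psi(h)\le\frac{F(x)-F(y)}{y-x}+\gamma(z-x)\ .
\end{equation}
\end{lemma}
\begin{proof}
Define $F_R(x)$ as $F(x)$, with $\A(x,R)$ in place of $\M_x$. Then
$F_R\to F$ as $R\to\infty$. On $N\otimes\A(x,R)$ we have
\[
S(\psi|\psi_N\otimes\o)=F_R(x)+S_{(x,R)}(\f)\ .
\]
The M\"obius map $m(x)=Rx/(R-x)$ takes $(x,R)$ to $(m(x),\infty)$ and tends
to the identity as $R\to\infty$. We have
$P_R\equiv U(m)^*PU(m)=R^{-2}\tau_R(K)$. Let $e^N(x)$ be the supremum of
$2\pi\psi(k)$ over $k\le P_R$ in $N\otimes\A(x,R)$, and $e(x)$ the same
supremum over $\A(x,R)$. Apply Theorem \ref{ant} with and without $N$ and
subtract:
\begin{equation}\label{two}
e^N(y)-e(x)\le\frac{F_R(x)-F_R(y)}{m(y)-m(x)}\le e^N(x)-e(y),
\qquad0<x<y<R\ .
\end{equation}
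By translation invariance $e(x)=R^{-2}q(R-x)$, where
\[
q(\ell)\equiv2\pi\sup\{\f(k):\ k\in\A(-\ell,0),\ k\le K\}\ge0\ .
\]
With $R=2\ell$, Theorem \ref{ant} gives $m(\ell)e(\ell)\le S_{(0,R)}(\f)$,
so $q(\ell)\le8C\ell^3$. It follows that, for fixed $x<z$,
\begin{equation}\label{incr}
\liminf_{R\to\infty}\big(e(x)-e(z)\big)\le\gamma(z-x)\ ,
\end{equation}
since otherwise the increments of $q$ along a progression of step $z-x$
would add up to more than $8C\ell^3$. By \eqref{two} for the pairs $(x,y)$
and $(y,z)$, and by \eqref{incr},
\[
\frac{F(y)-F(z)}{z-y}-\frac{F(x)-F(y)}{y-x}\le\gamma(z-x)\ .
\]
This is the stated convexity.

Next put $h_R=U(m)^*hU(m)$. Then $h_R\le P_R$, $h_R\in N\otimes\A(y,z)$ for
large $R$, and $\psi(h_R)\to\psi(h)$. Put $N$ in standard form and apply
Cor.~\ref{add} to $N'\otimes\A(z,R)$ and $P_R$. We get
$e^N(y)\ge2\pi\psi(h_R)+e(z)$. Now \eqref{hF} follows from \eqref{two} and
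\eqref{incr}.
\end{proof}
The constant $\gamma$ does not depend on $\psi$. We can therefore combine
this lemma with the second translation group $V$.
\begin{lemma}\label{ric}
$-F'(x)\le8\gamma/(1-e^{-x})$ for almost all $x>0$.
\end{lemma}
\begin{proof}
Put $j(u)=F(\log u)$, $u>1$. Fix $u_0\in\R$ and $u_1>\max(1,u_0)$. By
\eqref{wies}, $\psi\circ(\id\otimes\Ad V(u_0))$ is a state of
$N\otimes\M_{\log(u_1-u_0)}$ with marginals $\psi_N$ and $\f$. Its mutual
information function is $x\mapsto j(u_0+e^x)$. Lemma \ref{slope} applies
to it, after a translation. Hence $j''$ is a measure and
\[
(u-u_0)^2j''+(u-u_0)j'+2\gamma\ge0\qquad\text{on }u>\max(1,u_0)\ .
\]
So the singular part of $j''$ is positive. Optimizing over rational
$u_0<u$, and using $j'\le0$, we see that the density of $j''$ is at least
$j'^2/8\gamma$ almost everywhere. Thus $-j'$ is non-increasing, and
$(-1/j')'\ge1/8\gamma$ almost everywhere on the interval where $j'\ne0$.
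Therefore $-j'(u)\le8\gamma/(u-1)$.
\end{proof}
\begin{theorem}\label{finite}
If \eqref{weyl} holds, then $\k_\A<\infty$.
\end{theorem}
\begin{proof}
Let $h\in\A(-R,0)\otimes\A(1,R)$, $h\le P$. Choose a type I factor between
$\A(-R,0)$ and $\A(-R-1,\frac14)$, and finite projections $p_n\nearrow1$
in it. Apply the unital completely positive maps
$x\mapsto p_nxp_n+\o(x)(1-p_n)$ to the first tensor factor of $h$. This
preserves the inequality $h\le P$ and gives a sequence converging
$\sigma$-weakly to $h$. After a translation, it is thus enough to bound
$\o(h)$ for $h\le P$ in $N\otimes\A(\frac34,R)$, where
$N\subset\A(-R-2,0)$ is finite-dimensional. Here we identify this tensor
product with $N\vee\A(\frac34,R)$ when we apply $\o$ or $\f$.

For $\l>0$ let $\psi$ be the restriction of $\f$ to
$\delta_\l(N)\otimes\M_0$. We have $\l^{-1}\delta_\l(h)\le P$. Use
\eqref{hF} with $x=\l/4$, $y=\l/2$, $z=2\l R$, and Lemma \ref{ric}:
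\[
2\pi\f(\delta_\l(h))\le\frac{8\gamma\l}{1-e^{-\l/4}}+2\gamma R\l^2\ .
\]
As $\l\to0$, $\delta_\l(h)\to\o(h)$ weakly inside a fixed local algebra,
where $\f$ is normal. Hence $\k_\A\le32\gamma$.
\end{proof}

\section{The modular group of a transported vacuum}\label{modular}
In this section and the next we assume $\k\equiv\k_\A<\infty$. We put
$\B\equiv\A^d$, and $U$ now denotes the M\"obius representation of $\B$.
By strong additivity
\[
M_{(s)}\equiv\B\big((0,1+s)'\big)=\A(-\infty,0)\vee\A(1+s,\infty)\ .
\]
Let $\D_c$ be the algebra of elements of $\D$ that are norm continuous
under $\tau$. By smearing, $\pi_s(\D_c)''=M_{(s)}$.

\subsection{Translating one half-line}
\begin{lemma}\label{zeta}
There are a representation $\pi$ of $\D_c$, a selfadjoint operator
$\hat P\ge0$ with $\Ad e^{is\hat P}\circ\pi=\pi\circ\tau_s$ for $s\ge0$,
and a unit vector $\zeta$ that induces $\o_0$ and satisfies
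$\|\hat P^{1/2}\zeta\|^2\le\k/2\pi$.
\end{lemma}
\begin{proof}
Let $E>\k/2\pi$. We claim that $\o_0$ is a pointwise limit on $\D$ of
normal states $\r$ of $B(\H\otimes\H)$ with $\r(P)\le E$. If not, there is
$h=h^*\in\D$ with $\o_0(h)>0$ and $\r(h)\le0$ for all such $\r$. The pairs
$(\r(P),\r(h))$, for $\r$ of finite energy, form a convex subset of $\R^2$.
It misses $(-\infty,E]\times(0,\infty)$ and contains a point with first
coordinate $0$. Separation gives $h\le\l(P-E)$ for some $\l\ge0$. By the
definition of $\k$ this implies $\o_0(h)\le0$, a contradiction.

By compactness $\o_0$ extends to a state $\Psi$ of $B(\H\otimes\H)$ with
$\Psi(\min(P,n))\le\k/2\pi$ for all $n$. Let $(\pi,\zeta)$ be the GNS pair
of $\Psi$ on the $C^*$-algebra of all operators that are norm continuous
under $\tau$. If $E_n$ is the spectral projection of $P$ for $[0,n]$, then
$\pi(E_n)\zeta\to\zeta$. So the vectors $\pi(xE_n)\zeta$ are dense. The
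functions $s\mapsto e^{isP}xE_n$ are norm continuous, with spectrum in
$[0,\infty)$. Hence $\pi(e^{isP})=e^{is\hat P}$ with $\hat P\ge0$. Finally
$\hat P\pi(E_n)=\pi(PE_n)$ gives the energy bound.
\end{proof}
We write $\zeta_s\equiv e^{-is\hat P}\zeta$. For $s\ge0$ this vector
induces $\o_s$. The vectors whose functionals on $\D_c$ are normal in the
representation $\pi_0$ form a closed invariant subspace. On it we have
$\pi=\hat\pi\circ\pi_0$, with $\hat\pi$ a normal representation of
$M_{(0)}$. We extend $\hat\pi$ by zero on the complement.
\begin{proposition}\label{theta}
For small $|s|$ there is an isomorphism $\theta_s:M_{(0)}\to M_{(s)}$ that
is the identity on $\A(-\infty,0)$ and $\tau_s$ on $\A(1,\infty)$. The
vector $\xi_s$ representing $\o\circ\theta_s$ in the natural cone of
$(M_{(0)},\Om)$ satisfies $\|\xi_s-\Om\|=O(|s|^{1/2})$.
\end{proposition}
\begin{proof}
Let $s>0$. We have $|(\zeta,\zeta_s)|\ge1-\k s/2\pi>0$ for small $s$, so
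$\pi_0$ and $\pi_s$ are not disjoint on $\D_c$. They are factor
representations, hence quasi-equivalent. This gives $\theta_s$. The vectors
$\zeta$ and $\zeta_s$ induce $\o$ and $\o\circ\theta_s$ through $\hat\pi$.
By Raggio's inequality \cite{Rag}, the scalar product of the
representatives of two normal states in the natural cone is at least their
Uhlmann transition probability. So
$(\Om,\xi_s)\ge|(\zeta,\zeta_s)|^2\ge1-\k s/\pi$. For $s<0$, conjugate
$\theta_{-s/(1+s)}^{-1}$ by $\delta_{1+s}$.
\end{proof}

\subsection{Connes cocycles and piecewise M\"obius maps}
Let $\PM$ be the group of orientation preserving $C^1$ diffeomorphisms of
$S^1$ that are M\"obius between finitely many \emph{breaks}. For $x$ and
$g(x)$ in $\R$, let $\iota(g,x)$ be the jump of $g''/g'$ at $x$. It vanishes
iff $x$ is not a break, and
\begin{equation}\label{jump}
\iota(gk,x)=\iota(g,k(x))\,k'(x)+\iota(k,x)\ .
\end{equation}
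An element with at most three breaks is M\"obius. Indeed we may assume that
it fixes three points which include its breaks. A M\"obius map fixing $a$ and
$b$ has $g'(a)g'(b)=1$. So all three derivatives equal $1$ and each piece is
the identity.

A unitary $U(g)$ \emph{implements} $g\in\PM$ if $\Ad U(g)=\Ad U(m)$ on $\B(J)$
whenever $g$ agrees with $m\in\Mob$ on $J$. By strong additivity it suffices
to check this on a finite partition of $S^1$, and $U(g)$ is unique up to a
phase. The implemented elements form a group, and $U(g)\B(J)U(g)^*=\B(gJ)$.
If $g$ is supported in $\bar J$, then $U(g)\in\B(J)$. Put
\[
d(g)\equiv\min_{|z|=1}\|U(g)\Om-z\Om\|=\big(2-2|\o(U(g))|\big)^{1/2},
\]
with $d(g)=\infty$ if $g$ is not implemented. Then $d(gk)\le d(g)+d(k)$,
$d(g^{-1})=d(g)$, and $d=0$ on $\Mob$.
\begin{proposition}\label{bump}
Let $x_0<x_1<x_2<x_3$ range over a compact set of configurations in $\R$.
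For small $|\sigma|$ there is $k\in\PM$, supported in $[x_0,x_3]$ and with
breaks among the $x_i$, such that, uniformly,
\[
\iota(k,x_3)=\sigma,\qquad\|k-\id\|_{C^1}=O(|\sigma|),\qquad
d(k)=O(|\sigma|^{1/2})\ .
\]
\end{proposition}
\begin{proof}
By a M\"obius map send the points to $0,1,\varrho,\infty$, where $\varrho$
ranges over a compact subset of $(1,\infty)$. Define a $C^1$ diffeomorphism
of $\R_+$ by
\[
b(x)=\frac{x}{1+s-sx}\quad(x\le1),\qquad b(x)=1+(1+s)(x-1)\quad(x\ge1)\ .
\]
With $m(x)=1/(1-x)$, the map $(1+s)\,m\circ b\circ m^{-1}$ is the identity on
$(-\infty,0)$ and the translation by $s$ on $(1,\infty)$. So Prop.\
\ref{theta} gives an automorphism $\vartheta$ of $\B(\R_+)$ that acts on
$\B(0,1)$ and $\B(1,\infty)$ as the two M\"obius pieces of $b$.

The modular group of $\o$ on $\B(\R_+)$ is $\delta_\l$, $\l=e^{-2\pi t}$, and
that of $\o\circ\vartheta$ is $\vartheta^{-1}\delta_\l\vartheta$. Let
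$u_t=(D\,\o\circ\vartheta:D\o)_t\in\B(\R_+)$. Then $\delta_\l^{-1}(u_t)$
implements the map $k$ given by
\[
k(x)=\l^{-1}b^{-1}\big(\l\,b(x)\big)\quad(x>0),\qquad k(x)=x\quad(x\le0)\ .
\]
It has derivative $1$ at $0$ and $\infty$, so $k\in\PM$. Choose
$\l=1/b(\varrho)$. The breaks of $k$ are then among $0,1,\varrho,\infty$, and
$k(x)=x+s(\varrho-1)$ for $x\ge\varrho$. In the original coordinate, the jump
at $x_3$ is therefore $s$ times a non-zero continuous function of the
configuration. This fixes $s=O(|\sigma|)$ and gives the $C^1$ bound.

Let $\Delta$ be the relative modular operator of $\o\circ\vartheta$ and $\o$.
Then $u_t\Om=\Delta^{it}\Om$, while $\Delta^{1/2}\Om$ represents
$\o\circ\vartheta$ in the natural cone. For bounded $t$ we have
$|a^{it}-1|\le{\rm const}\,|a^{1/2}-1|$ for all $a>0$. Hence
$\|u_t\Om-\Om\|=O(|s|^{1/2})$.
\end{proof}

\section{Discretization and diffeomorphism covariance}\label{discr}
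We approximate a smooth diffeomorphism by elements of $\PM$ with $n$ cells.
Doubling $n$ makes a correction of relative size $n^{-2}$ in each cell. By
Prop.~\ref{bump} each correction costs $n^{-1}$, so the triangle inequality
just fails to give convergence. The decay of vacuum correlations supplies
the missing gain.

\subsection{Estimates for many cells}
For $g\in\PM$ with compact support in $\R$ and $\ell>0$ put
\[
|g|_\ell\equiv\max\big(\ell^{-1}\|g-\id\|_\infty,\ \|g'-1\|_\infty,\
\ell\|g''\|_\infty\big)\ .
\]
In the next two lemmas, the constants and the meaning of ``small'' depend
only on $N$ and $\k$.
\begin{lemma}\label{cell}
Let $g\in\PM$ be supported in an interval of length $4\ell$, with at most $N$
breaks and $|g|_\ell\le\e$ small. Then $d(g)=O(\e^{1/2})$.
\end{lemma}
\begin{proof}
Rescale so that the support lies in $[0,1]$. All jumps are $O(\e)$. Take the
auxiliary points $-3,-2,-1$ and a break $x$ of $g$. Let $k$ be given by
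Prop.~\ref{bump} for these four points and $\sigma=\iota(g,x)$. By
\eqref{jump}, the breaks of $gk^{-1}$ are among the images under $k$ of the
auxiliary points and of the other breaks of $g$. All points have moved by
$O(\e)$ and all jumps are still $O(\e)$. Repeat with the moved auxiliary
points. After at most $N$ steps there are at most three breaks, so what
remains is M\"obius.
\end{proof}
We shall use the following \emph{interpolation}. Let $p_1,p_2,p_3$ be the
parabolic one-parameter groups fixing $\frac14,\frac12,\frac34$. Their
generators are a basis of the Lie algebra of $\Mob$. So $m\in\Mob$ at small
distance $\e$ from the identity equals $p_1(t_1)p_2(t_2)p_3(t_3)$ with
$t_i=O(\e)$. Use $\id$, $p_1(t_1)$, $p_1(t_1)p_2(t_2)$ and $m$ on the four
quarters of $[0,1]$. This gives a $C^1$ map that joins $\id$ to $m$ with three
breaks, and is within $O(\e)$ of the identity together with two derivatives.
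By scaling, the same can be done on any interval.
\begin{lemma}\label{cells}
Let $g\in\PM$ be supported in $[0,1]$ and $\ell=1/n$. Assume that $g$ has at
most $N$ breaks in each interval of length $\ell$, and $|g|_\ell\le\e$ is
small. Then $d(g)=O(n^{2/3}\e^{1/2})$.
\end{lemma}
\begin{proof}
By interpolation there is $f_i\in\PM$, supported in
$[(4i-1)\ell,(4i+3)\ell]$, that agrees with $g$ on $[4i\ell,(4i+2)\ell]$. It has
$O(1)$ breaks and $|f_i|_\ell=O(\e)$. Put $f=\prod f_i$. Then $f^{-1}g$ is the
identity on every $[4i\ell,(4i+2)\ell]$. So both $f$ and $f^{-1}g$ are products
of $O(n)$ maps supported in consecutive intervals of length $4\ell$. By Lemma
\ref{cell} each factor has $d\le a$, where $a=O(\e^{1/2})$.

Divide the factors of such a product into $L\le n$ classes, according to their
index modulo $L$. Let $u_1,\dots,u_r$, with $r=O(n/L)$, implement the factors in
one class, from left to right. Put $v_i=u_1\cdots u_i$ and
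$d_i^2=2-2|\o(v_i)|$. Apply Lemma \ref{cluster}, with $k=1$, to the real and
imaginary parts of $v_i-\o(v_i)$ and $u_{i+1}-\o(u_{i+1})$. The cross ratio is at
most $1/L$, so
\[
|\o(v_{i+1})-\o(v_i)\o(u_{i+1})|\le16\,a\,d_i/L\ .
\]
Hence $d_{i+1}^2\le d_i^2+a^2+32ad_i/L$. Summing, we get
$\max_id_i\le a\sqrt r+32ar/L$. Adding the classes gives
$d(g)=O\big(a(\sqrt{nL}+n/L)\big)$. Take $L=\lceil n^{1/3}\rceil$.
\end{proof}

\subsection{The action of $\Diff(S^1)$}
\begin{theorem}\label{diff}
If $\k_\A<\infty$, then $\A^d$ is conformal.
\end{theorem}
\begin{proof}
Put $\ell_n=2^{-n}$. Call a sequence $g_n\in\PM$ \emph{admissible} for
$g\in\Diff(S^1)$ if, in the angle variable, $g_n$ has a bounded number of
breaks in each arc of length $\ell_n$ and
\[
\|(g_n-g)^{(j)}\|_\infty=O(\ell_n^{3-j}),\qquad j=0,1,2\ .
\]
By the chain rule, products and inverses of admissible sequences are admissible
for the products and inverses. Constant sequences in $\Mob$ are admissible. We
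use repeatedly that a bounded sequence in $\B(J)$ converges strongly if it
converges on $\Om$.

\emph{Uniqueness.} Let $g_n$ be admissible for the identity. By interpolation,
for large $n$ it is a product of two such sequences, each supported in a fixed
interval. Lemma \ref{cells} gives $d=O(\ell_n^{1/3})$ for each of them. So
$U(g_n)\to1$ in the projective unitary group.

Let $G$ be the set of $g\in\Diff(S^1)$ having an admissible sequence of
implemented maps such that $U(g_n)$ converges in that group. By the above, $G$
is a subgroup containing $\Mob$, the limit $U(g)$ depends only on $g$, and $U$
is a projective representation of $G$.

\emph{Existence.} Let $g$ be supported in $[0,1]$, with $\e=\|g-\id\|_{C^3}$
small. Let $m_i$ be the M\"obius map with the same $2$-jet as $g$ at $i\ell_n$.
By Taylor's formula $(g-m_i)^{(j)}=O(\e\ell_n^{3-j})$ within distance $\ell_n$ of
that point. On $[i\ell_n,(i+1)\ell_n]$ define $g_n$ as $m_i$ composed with the
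interpolation from $\id$ to $m_i^{-1}m_{i+1}$. Then $g_n$ is supported in $[0,1]$,
$g_0=\id$, and $g_n$ is admissible with constants $O(\e)$. Both
$g_n^{-1}g_{n+1}$ and $g_{n+1}g_n^{-1}$ have $|\cdot|_{\ell_n}=O(\e\ell_n^2)$. By
Lemma \ref{cells},
\[
d(g_n^{-1}g_{n+1})+d(g_{n+1}g_n^{-1})=O(\e^{1/2}2^{-n/3})\ .
\]
So all $g_n$ are implemented. With suitable phases, $U(g_n)$ and $z_nU(g_n)^*$
converge strongly to isometries $W,W'\in\B(0,1)$. Then $z_n\to WW'$, so $W$ is
unitary. Thus $g\in G$ and $\|W\Om-\Om\|=O(\e^{1/2})$.

The same holds for any interval. A diffeomorphism close to the identity is a
product of two that are close to the identity and supported in fixed
intervals. So $G=\Diff(S^1)$ and $U$ is strongly continuous. The group of
diffeomorphisms supported in $\bar J$ is connected, hence it is mapped into
$\B(J)$. Finally $\Ad U(g)(\B(J))\subset\B(J_1)$ for every interval
$J_1\supset\overline{gJ}$. By continuity from outside, and the same for
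$g^{-1}$, we get $\Ad U(g)(\B(J))=\B(gJ)$.
\end{proof}
Theorems \ref{finite} and \ref{diff} give our first main result.
\begin{theorem}\label{main1}
Let $\A$ be a local M\"obius covariant net with
\[
\liminf_{t\to0^+}\ t\log\Tr(e^{-tL_0})<\infty\ .
\]
Then $\A^d$ is conformal. In particular $\A$ is conformal if it is strongly
additive.
\end{theorem}

\section{Entropy and central charge}
\subsection{The coefficient of the logarithm}
\begin{proposition}\label{sharp}
If $\A$ is split and $\k_\A<\infty$, then $c(\A^d)\le6\k_\A$.
\end{proposition}
\begin{proof}
Let $T$ and $c$ refer to $\B=\A^d$. Let $f$ be a step function, equal to $0$ on
$(-\infty,0]$ and to $1$ on $[1,\infty)$ (Appendix \ref{nets}). For small $s\ge0$
we have $\theta_s=\Ad e^{isT(f)}$ on $M_{(0)}$, because this holds on both
half-lines.

Let $g\in\Diff(S^1)$ be the identity on $[0,1]$, and put $u=U(g)^*\in M_{(0)}$.
Both $\Om$ and $u\Om$ are in the domain of $T(f)$. By \eqref{schw},
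\[
\o(u^*\theta_s(u))=1-i\alpha s+o(s),\qquad
\alpha\equiv\frac c{24\pi}\int_1^\infty Sg\,{\rm d}x\ .
\]
We now compute the same function with Lemma \ref{zeta}. Put $\hat u=\hat\pi(u)$,
$\eta=\hat u\zeta$ and $\eta_s=e^{-is\hat P}\eta$. By Kaplansky's density theorem
$\hat\pi(\theta_s(u))\zeta=e^{is\hat P}\hat u\zeta_s$. So
\begin{align*}
\o(u^*\theta_s(u))&=(\eta_s,\hat u\zeta_s)\\
&=(\eta_s,\eta)+(\zeta,\zeta_s)-1+\big(\eta_s-\eta,\hat u(\zeta_s-\zeta)\big)\ .
\end{align*}
With $E=\|\hat P^{1/2}\zeta\|^2$ we have $(\zeta,\zeta_s)=1-iEs+o(s)$. Taking real
parts, $\|\zeta_s-\zeta\|^2$ and $\|\eta_s-\hat u\zeta_s\|^2$ are $o(s)$. Hence so is
$\|\eta_s-\eta\|^2$, and the last term above is $o(s)$. Therefore
\[
(\eta,e^{is\hat P}\eta)=1+i(E-\alpha)s+o(s)\ .
\]
Multiply the imaginary part by $\l^2e^{-\l s}$ and integrate over $s>0$. The left
side gives $(\eta,\l^2\hat P(\l^2+\hat P^2)^{-1}\eta)\ge0$. The right side tends to
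$E-\alpha$ as $\l\to\infty$. Thus $\alpha\le E\le\k_\A/2\pi$.

It remains to choose $g$. For $0<q<1$ let $m(x)=1+(x-1)/(1-q(x-1))$. It maps
$[1,\infty]$ onto the arc that goes from $1$ through $\infty$ to $1-1/q<0$. Let
$\chi$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. Put
$g=\id+\chi((x-1)/\e)(m-\id)$ on $[1,1+\e]$, and $g=m$ on $[1+\e,\infty]$. For small
$\e$ this extends to a diffeomorphism of $S^1$ that is the identity on $[0,1]$. On
$[1,1+\e]$ the function $w=g''/g'$ is bounded uniformly in $\e$. Since $Sm=0$,
\[
\int_1^\infty Sg\,{\rm d}x=w(1+\e)-\frac12\int_1^{1+\e}w^2\,{\rm d}x\
\longrightarrow\ 2q\qquad(\e\to0)\ .
\]
Letting $q\to1$ we get $c/12\pi\le\k_\A/2\pi$.
\end{proof}
\begin{theorem}\label{main2}
Let $\A$ be a local M\"obius covariant net. Then $\A^d$ is conformal if and only if
$\liminf_{\e\to0^+}\I(\e)/\log(1/\e)<\infty$. In this case
\[
\lim_{\e\to0^+}\frac{\I(\e)}{\log(1/\e)}=\k_\A=\frac{c(\A^d)}6\ .
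\]
\end{theorem}
\begin{proof}
If the lower limit is finite, $\A^d$ is conformal by Prop.~\ref{lower} and Theorem
\ref{diff}. Conversely let $\A^d$ be conformal. We have $\A(-1,0)\subset\A^d(-1,0)$
and $\A(\e,\infty)=\A^d(\e,\infty)$. So $\A$ is split, and its mutual information is
at most that of $\A^d$. By Prop.~\ref{upper} the upper limit is at most
$c(\A^d)/6$. By Props.\ \ref{lower} and \ref{sharp} the lower limit is at least
$\k_\A\ge c(\A^d)/6$.
\end{proof}

\subsection{Strong additivity}
\begin{theorem}\label{main3}
Let $\A$ be a conformal net with central charge $c$. Then $\A^d$ is conformal and
$c(\A^d)\le c$. The following are equivalent:
\begin{itemize}
\item[$(a)$] $\A$ is strongly additive;
\item[$(b)$] $c(\A^d)=c$;
\item[$(c)$] $\I(\e)/\log(1/\e)\to c/6$ as $\e\to0^+$.
\end{itemize}
\end{theorem}
\begin{proof}
The first assertion and $(b)\Leftrightarrow(c)$ follow from Prop.~\ref{upper} and
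Theorem \ref{main2}. That theorem holds for any conformal structure on $\A^d$, so
it also gives $(a)\Rightarrow(b)$.

Assume $(b)$. We may suppose $c>0$, as otherwise $\A$ is trivial. Let $T$ and $T^d$
be the stress-energy tensors of $\A$ and $\B=\A^d$. By \eqref{2pt}, the maps
$f\mapsto T(f)\Om$ and $f\mapsto T^d(f)\Om$ embed the same irreducible representation
of the translation-dilation group in $\H$. By Schur's lemma there is
$z\in\mathbb C$ with
\[
(T(f)\Om,T^d(g)\Om)=z\,(T^d(f)\Om,T^d(g)\Om),\qquad f,g\in C_c^\infty(\R)\ .
\]
By continuity this also holds for the step function $f$ of the previous proof.
Both $e^{isT(f)}$ and $e^{isT^d(f)}$ implement $\theta_s$ on $M_{(0)}$. Put
$\xi=T(f)\Om-T^d(f)\Om$. Differentiating $\o(\theta_s(y))$ at $s=0$ gives
${\rm Im}(\xi,y\Om)=0$ for all selfadjoint $y\in M_{(0)}$. By Haag duality and
modular theory, $\xi\in\overline{\B(0,1)_{\rm sa}\Om}$.

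Take $0\ne g\ge0$ with compact support and put $g_r(x)=g(x+r)$. Lemma
\ref{cluster} for $\B$, with $k=2$, gives $(\xi,T^d(g_r)\Om)=O(r^{-4})$ as
$r\to\infty$. On the other hand
\[
(\xi,T^d(g_r)\Om)=(z-1)\frac c{8\pi^2}\iint\frac{f(x)g_r(y)}{(x-y)^4}\,
{\rm d}x\,{\rm d}y\ ,
\]
and the integral is of exact order $r^{-3}$. So $z=1$.

Now let $f\in C_c^\infty(\R)$ be real, with support in a bounded interval $J$. The
vectors $T(f)\Om$ and $T^d(f)\Om$ have equal norms by $(b)$, so $z=1$ shows that they
coincide. Both operators are affiliated with $\B(J)$, hence they agree on
$\B(J')\Om$. Smearing over small rotations shows that this space contains a core for
the conformal Hamiltonian of $\B$, thus for $T^d(f)$. Therefore $T(f)=T^d(f)$.

Given a bounded interval $I$, choose $f$ equal near $\bar I$ to the generator of the
dilations of $I$. Then $\Ad e^{itT(f)}$ gives the modular groups of both $\A(I)$ and
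$\B(I)$. As $\Om$ is cyclic for $\A(I)$, Takesaki's theorem gives $\A(I)=\B(I)$.
\end{proof}
\begin{corollary}
For the Virasoro net with central charge $c>1$, the limit of $\I(\e)/\log(1/\e)$
exists and is strictly less than $c/6$.
\end{corollary}
\begin{proof}
This net is not strongly additive \cite{BS}.
\end{proof}

\appendix
\section{Appendix. M\"obius covariant nets}\label{nets}
A \emph{local M\"obius covariant net} is an isotone map $I\mapsto\A(I)$ from the
proper intervals of $S^1=\R\cup\{\infty\}$ to von Neumann algebras on a separable
Hilbert space $\H$, such that the algebras of disjoint intervals commute. It is
covariant under a positive energy representation $U$ of $\Mob$, which has a
cyclic invariant unit vector $\Om$, unique up to a phase. Scalar products are
linear in the second variable, and $\o=(\Om,\cdot\,\Om)$.

The positive operators $P$ and $K$ generate the flows of $\partial_x$ and
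$x^2\partial_x$, and $L_0=\frac12(P+K)$. We write $\tau_s=\Ad e^{isP}$, and
$\delta_\l$ for the action of $x\mapsto\l x$. Thus $\delta_\l(P)=\l P$.

We use the following standard facts, see \cite{FJ,GLW}. Each $\A(I)$ is a factor
with $\Om$ cyclic and separating, and $\A(I)'=\A(I')$. The net is continuous from
inside and from outside. The modular group of $\A(0,\infty)$ is
$\delta_{e^{-2\pi t}}$, and its modular conjugation implements $x\mapsto-x$. For
$y\in\A(\R_\pm)$ we have $\delta_\l(y)\to\o(y)$ weakly as $\l\to0$ or $\l\to\infty$.
The same holds as $\l\to0$ for $y$ localized in a bounded interval.

The net is \emph{split} if $\A(I)\subset\A(J)$ has an intermediate type I factor
whenever $\bar I\subset J$. It is \emph{strongly additive} if $\A(I)$ is generated by
the algebras of the two components of $I$ minus a point. The \emph{dual net} is
\[
\A^d(a,b)\equiv\A(-\infty,b)\cap\A(a,\infty)\ .
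\]
By \cite{GLW} it extends to a strongly additive local M\"obius covariant net with the
same vacuum, translations, dilations and half-line algebras. Moreover $\A=\A^d$ iff
$\A$ is strongly additive.

We need a vector form of the cluster theorem of Fredenhagen and J\"or\ss\ \cite{FJ}.
\begin{lemma}\label{cluster}
Let $-\infty\le a_1<b_1<a_2<b_2$ and $\xi_i\in\overline{\A(a_i,b_i)_{\rm sa}\Om}$. Assume
that $\xi_2$ lies in a $U$-invariant subspace on which $L_0\ge k$, where
$k\in\mathbb N$. Then
\[
|(\xi_1,\xi_2)|\le(4{\sf x})^k\|\xi_1\|\|\xi_2\|,\qquad
{\sf x}\equiv\frac{(b_1-a_1)(b_2-a_2)}{(a_2-a_1)(b_2-b_1)}\ .
\]
\end{lemma}
\begin{proof}
We may assume that $\e\equiv2\sqrt{\sf x}<1$, and that the intervals are antipodal arcs
of length $\alpha$, with $\sin^2(\alpha/2)={\sf x}$. By locality
$G(z)=(\xi_1,z^{L_0}\xi_2)$ is real for $|z|=1$, $|\arg z|<\pi-\alpha$. By reflection it
extends holomorphically to $|z+1|>\e$, bounded by $\|\xi_1\|\|\xi_2\|$, with zeros of
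order at least $k$ at $0$ and $\infty$. In the disc variable $w=\e/(z+1)$ these zeros
are $\e$ and $0$, while $z=1$ is $w=\e/2$. The Schwarz lemma gives the bound.
\end{proof}

\noindent{\bf Conformal nets.} The net is \emph{conformal} if $U$ extends to a strongly
continuous projective representation of $\Diff(S^1)$ that acts covariantly, with
$U(g)\in\A(I)$ when $g$ is supported in $\bar I$. Let $\H^\infty$ be the space of smooth
vectors of $L_0$. We then have the following, see \cite{CW,FH}.

Each smooth real vector field $f(x)\partial_x$ on $S^1$ gives a selfadjoint operator
$T(f)$ that generates its flow, with $\o(T(f))=0$. Every core for $L_0$ is a core for
$T(f)$. The unitaries $U(g)$ preserve $\H^\infty$ and, with $Sg$ the Schwarzian
derivative,
\begin{equation}\label{schw}
U(g)T(f)U(g)^*=T(g_*f)-\frac c{24\pi}\int f\,Sg\,{\rm d}x\ .
\end{equation}
The matrix elements of $T$ on $\H^\infty$ are smooth quadratic differentials on $S^1$,
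so
\begin{equation}\label{dens}
(\xi,T(f)\eta)=\int f\,t_{\xi,\eta}\,{\rm d}x,\qquad t_{\xi,\eta}(x)=O(x^{-4})\ .
\end{equation}
For $f,g\in C_c^\infty(\R)$, with $\hat f(p)=\int f(x)e^{ipx}{\rm d}x$,
\begin{equation}\label{2pt}
(T(f)\Om,T(g)\Om)=\frac c{48\pi^2}\int_0^\infty p^3\,\overline{\hat f(p)}\,\hat g(p)\,{\rm d}p\ .
\end{equation}
Put $\|f\|_{3/2}=\sum_k|f_k|(1+|k|^{3/2})$, where $f_k$ are the Fourier coefficients of
the vector field in the angle variable. Carpi and Weiner \cite{CW} show that $T(f)$ is
defined and essentially selfadjoint on $\H^\infty$ whenever this norm is finite, with
$\|T(f)\xi\|\le{\rm const}\,\|f\|_{3/2}\|(1+L_0)\xi\|$. Moreover $e^{iT(f)}$ is strongly
continuous in this norm.

This applies to a \emph{step function}, by which we mean a smooth $f$ on $\R$ equal to
$0$ on $(-\infty,a]$ and to $1$ on $[b,\infty)$. Let $\chi\in C_c^\infty(\R)$ be $1$ near $0$.
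The vector field $f-f\chi(\cdot/n)$ has Fourier coefficients
$O(\min(n^{-3},|k|^{-3}))$, so its norm tends to $0$. Hence \eqref{dens} and the vacuum
expectation of \eqref{schw} hold for $f$. Also, for $s\ge0$, $\Ad e^{isT(f)}$ is the
identity on $\A(-\infty,a)$ and $\tau_s$ on $\A(b,\infty)$.

\section{Appendix. Entropy and half-sided translations}\label{math}
Let $M$ be a von Neumann algebra with a cyclic and separating unit vector $\Om$, vector
state $\o$ and modular operator $\Delta$. We use Araki's perturbation theory
\cite{Ar}, \cite[Ch.~12]{OP}. For $l=l^*\in M$, the functional $\o^l$ is induced by
$e^{(\log\Delta+l)/2}\Om$, and its modular operator relative to $\o$ is
$e^{\log\Delta+l}$. Put $\p(l)\equiv\log\o^l(1)$. Then $\p$ is strongly continuous on
bounded sets, and norm differentiable with derivative $e^{-\p(l)}\o^l$. With $\r$
denoting normal states,
\begin{equation}\label{var}
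S(\r|\o)=\sup_l\{\r(l)-\p(l)\},\qquad\p(l)=\max_\r\{\r(l)-S(\r|\o)\}\ ,
\end{equation}
and the maximum is attained at $e^{-\p(l)}\o^l$. Call $\r$ \emph{comparable} to $\o$ if
$\l^{-1}\o\le\r\le\l\o$ for some $\l>0$. If $l$ is entire for the modular group, then
$\o^l$ is comparable to $\o$. Conversely every comparable state is $\o^l$ for a bounded
$l$ \cite{Ar}.

Let now $P\ge0$ with $P\Om=0$, and put $\tau_s=\Ad e^{isP}$, $M_s=\tau_s(M)$. Assume that
$M_s\subset M$ for $s\ge0$. Borchers' theorem \cite{Bo} gives
$\Delta^{it}P\Delta^{-it}=e^{-2\pi t}P$ and $JPJ=P$. So, on the smooth vectors of the group
generated by $\Delta^{it}$ and $e^{isP}$, the modular operator of $M_s$ satisfies
\begin{equation}\label{bor}
\log\Delta_s=\log\Delta+2\pi sP\ .
\end{equation}
Let $S_s(\r)$ be the entropy relative to $\o$ on $M_s$, and $\p_s=\p\circ\tau_{-s}$. Put
\[
e_s(\r)\equiv\sup\{\r(h):\ h\in M_s,\ h\le P\}\in[0,\infty]\ .
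\]
\begin{lemma}\label{restr}
Let $l=l^*\in M$ be entire and $s>0$. There is $l'=l'^*\in M_s$ with $\p_s(l')=0$, hence
$\o(l')\le0$, such that $l-\p(l)-l'\le2\pi sP$.
\end{lemma}
\begin{proof}
We may assume $\p(l)=0$. The restriction of the state $\o^l$ to $M_s$ is comparable to
$\o$, so it is the perturbation of $\o$ by some $l'\in M_s$ with $\p_s(l')=0$. The two
relative modular operators are given by the closures of the form
$x\Om\mapsto\o^l(xx^*)$ on $M\Om$ and on $M_s\Om$. Hence
$e^{\log\Delta+l}\le e^{\log\Delta_s+l'}$. Now use the operator monotonicity of the
logarithm and \eqref{bor}.
\end{proof}
We call $l$ \emph{smooth} if $s\mapsto\tau_s(l)$ is norm smooth, and we put
$\dot l=i[P,l]$. Averaging over small $s>0$ shows that smooth elements are boundedly
strongly dense in $M$.
\begin{lemma}\label{flow}
Let $l=l^*\in M$ be smooth and $\f=e^{-\p(l)}\o^l$. Let $h\in M$ and $k\in M'$ be
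selfadjoint, with $h+k\le P$ and $\Delta^{it}k\Delta^{-it}\to0$ weakly as $t\to\infty$. Then
$2\pi\f(h)+\f(\dot l)\le0$.
\end{lemma}
\begin{proof}
Put $G=\log\Delta+l$. By the Dyson series $e^{itG}\Delta^{-it}$ is smooth. So $e^{itG}$
preserves the domain $D(P)$, and there
\begin{equation}\label{ode}
e^{-itG}Pe^{itG}=e^{2\pi t}P+\int_0^te^{2\pi(t-r)}e^{-irG}\,\dot l\,e^{irG}\,{\rm d}r\ ,
\end{equation}
which is the integrated form of $i[P,G]=2\pi P+\dot l$. In particular
\[
Pe^{itG}\Om=t\int_0^1e^{2\pi t(1-r)}e^{it(1-r)G}\,\dot l\,e^{itrG}\Om\,{\rm d}r\ .
\]
For $x\in M$, the function $e^{z_1G}xe^{z_2G}\Om$ is bounded and continuous on
${\rm Re}\,z_j\ge0$, ${\rm Re}(z_1+z_2)\le\frac12$, and analytic inside \cite{Ar}. So the
right side extends to $-\frac12\le{\rm Im}\,t\le0$. As $P$ is selfadjoint, the unit vector
$\xi=e^{-\p(l)/2}e^{G/2}\Om$ lies in $D(P)$.

The vectors $\xi_t=e^{itG}\xi$ all induce $\f$ on $M$. As $t\to-\infty$, eq.~\eqref{ode}
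gives $(\xi_t,P\xi_t)\to-\f(\dot l)/2\pi$, while
$(\xi_t,k\xi_t)=(\xi,\Delta^{-it}k\Delta^{it}\xi)\to0$. Evaluate $h+k\le P$ on $\xi_t$.
\end{proof}
\begin{theorem}\label{ant}
For $a<b$ and any normal state $\r$ of $M_a$ we have, in $[0,\infty]$,
\[
S_b(\r)+2\pi(b-a)\,e_b(\r)\ \le\ S_a(\r)\ \le\ S_b(\r)+2\pi(b-a)\,e_a(\r)\ .
\]
\end{theorem}
\begin{proof}
For the second inequality take $a=0$, $b=s$. With $l$ and $l'$ as in Lemma \ref{restr},
\[
\r(l)-\p(l)=\r(l')+\r(l-\p(l)-l')\le S_s(\r)+2\pi s\,e_0(\r)\ .
\]
Take the supremum over entire $l$.

For the first take $a=-s$, $b=0$. Let $l,h\in M$ be smooth and selfadjoint, with $h\le P$.
Put $l_r=\tau_r(l+2\pi rh)\in M$ for $0\le r\le s$, and let $\f_r$ be the corresponding
normalized perturbed state. By Lemma \ref{flow} for $l_r$ and $\tau_r(h)$,
\[
\frac{\rm d}{{\rm d}r}\,\p(l_r)=\f_r\big(\dot l_r+2\pi\tau_r(h)\big)\le0\ .
\]
So $\p_{-s}(l+2\pi sh)=\p(l_s)\le\p(l)$, and
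\[
S_{-s}(\r)\ge\r(l)-\p(l)+2\pi s\,\r(h)\ .
\]
Take the supremum over $l$ and $h$; smoothing preserves the condition $h\le P$.
\end{proof}
Let ${\cal C}$ be the space spanned by the elements of $M'$ obtained by smearing with
test functions on the above group, supported on transformations that map $M'$ into
itself. Then ${\cal C}\Om$ consists of smooth vectors and is a core for $P$.
\begin{corollary}\label{add}
If $h\in M$, $h'\in M'$, $h\le P$ and $h'\le P$, then $h+h'\le P$.
\end{corollary}
\begin{proof}
Replacing $h$ by $\tau_s(h)$ and then letting $s\to0^+$, we may assume $h\in M_s$ with
$s>0$. Let $x\in{\cal C}$ be invertible and $\xi=x\Om$ of norm one, with vector state $\r$.
For $r\ge0$, $\r$ is comparable to $\o$ on $M_r$. So it is the perturbation of $\o$ by a
bounded $l\in M_r$, and $S_r(\r)=\r(l)$. The spatial derivative of $\r|_{M_r}$ with respect
to $\o|_{M_r'}$ is $e^{\log\Delta_r+l}$. Hence the relative entropy on $M_r'$ is
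\[
S'_r(\r)=(\xi,(\log\Delta_r+l)\xi)=(\xi,\log\Delta_r\,\xi)+S_r(\r)\ .
\]
Theorem \ref{ant} applies to the commutants too, by conjugation with $J$. Together with
\eqref{bor} it gives
\[
2\pi s\,\r(h+h')\le\big(S_0(\r)-S_s(\r)\big)+\big(S'_s(\r)-S'_0(\r)\big)=2\pi s\,\r(P)\ .
\]
For general $x\in{\cal C}$, tensor $M$ with the $2\times2$ matrices in their tracial standard
form. Use the invertible element
$\left(\begin{smallmatrix}x&\e\\ \e&0\end{smallmatrix}\right)$ of the commutant and let
$\e\to0$. The inequality then holds on the core ${\cal C}\Om$.
\end{proof}
\begin{corollary}\label{drop}
Let $\A$ be a local M\"obius covariant net. Let $h$ and $k$ be selfadjoint and localized
in two half-lines at positive distance. If $\o(k)=0$ and $h+k\le P$, then $h\le P$.
\end{corollary}
\begin{proof}
By translation and reflection, assume $h\in M=\A(0,\infty)$ and $k\in\A(-\infty,-2s)$ with
$s>0$. Averaging both over small positive translations, we may take $h$ smooth and
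$k\in\A(-\infty,-s)$. Then Lemma \ref{flow} applies to $\tau_r(h)$ and $\tau_r(k)$ for
$0\le r\le s$. So the proof of Theorem \ref{ant} gives
\[
S_0(\r)+2\pi s\,\r(h)\le S_{-s}(\r)\le S_0(\r)+2\pi s\,\r(P)
\]
for every normal state $\r$ of $B(\H)$. Vector states from ${\cal C}\Om$ are dominated by a
multiple of $\o$ on $M$, so they have $S_0(\r)<\infty$. Thus $h\le P$ on a core.
\end{proof}

\section{Final comments}
Theorem \ref{main2} carries the constraints of Virasoro theory over to nets for which no
stress-energy tensor is given. For any local M\"obius covariant net, the limit of
$6\,\I(\e)/\log(1/\e)$ exists in $[0,\infty]$. If it is less than $1$, it belongs to the
discrete series $1-6/m(m+1)$. A non-trivial strongly additive net with such a value is
one of those classified in \cite{KL1}.

We have not decided whether \eqref{weyl} can be weakened to the split property in
Theorem \ref{main1}. By our results, a strongly additive counterexample would need both
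$t\log\Tr(e^{-tL_0})\to\infty$ and $\I(\e)/\log(1/\e)\to\infty$.

\end{document}
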